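# Orientational order for the Onsager, Maier–Saupe and Heisenberg fluids in dimension three and higher

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Onsager and Maier–Saupe interactions are the standard models for the alignment of molecules in a nematic liquid crystal. Alignment had been proved when the positions lie on a lattice, when the orientations take finitely many values, and for planar spins. We prove it for particles moving in $\mathbb R^d$, $d\ge3$, with orientations on a sphere of any dimension and interactions of finite range. The result covers purely repulsive gases at high activity, hard spheres at low temperature, and the corresponding Heisenberg fluids.

## 1 Introduction and statement of the results

The molecules of a nematic liquid crystal share a preferred axis, although the forces between them single out no direction. In Onsager's theory [16], two molecules at an angle $\varphi$ repel each other in proportion to $|\sin\varphi|$. In that of Maier and Saupe [15] the cost is $\sin^2\varphi$, and in the Heisenberg fluid it is $1-\cos\varphi$. All three models order in the mean-field approximation. The question is whether they order when the interaction has finite range and both positions and orientations are continuous.

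For finitely many orientations, contour and percolation methods apply. They give order for lattice rods and dimers ([12], [6]), for hard plates [7], for the Ising fluid [11] and for the continuum Potts model [10]. For planar spins, correlation inequalities allow a comparison with a lattice model [20], and the XY model also orders on Poisson–Voronoi graphs [5]. For orientations on a higher-dimensional sphere these inequalities are not available. On $\mathbb Z^d$ one can use reflection positivity ([8], and [2] for nematics) or Balaban's renormalization [3], and a special kind of disorder is treated in [9]. Spontaneous magnetization of the quantum ferromagnet on $\mathbb Z^d$ was recently announced in [17]. To our knowledge, the breaking of a non-abelian continuous symmetry has not been proved for a translation-invariant classical fluid with finite-range interactions.

Our proof resembles the argument with which Poudevigne-Auboiron [18] found macroscopic cycles on random regular graphs, since extended by Klippel [13]. That argument plays two facts against each other. Following the number of cycles as links are added shows that cycles must often come back next to themselves, while the sparsity of small sets forbids this for small cycles. The second fact relies on expansion and fails in Euclidean space. We use a probabilistic sparsity estimate, which comes from the matrix-tree count of Euler tours [1] and needs only transience. Together with a count of cycles, it shows that, in the loop representation of the orientations, most strands reach the boundary.

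We now define the models. Fix $d\ge3$ and $N\ge2$. Let $\mathbb S$ be the unit sphere of $\mathbb R^N$, with its uniform probability measure $ds$, and let $\mathbf e\in\mathbb S$. The cost of two orientations is
$$D(s,s')=1-F(s\cdot s'),\qquad F(t)=\sum_{j\ge1}f_jt^j,\quad f_j\ge0,\quad \sum_jf_j=1 .$$
We assume that for some $\gamma,c,C>0$,
$$c\,u^\gamma\le\int 1_{\{D(s,\mathbf e)\le u\}}\,ds\le C\,u^\gamma\qquad(0<u\le1).\tag{1}$$
The Heisenberg and Maier–Saupe costs correspond to $F(t)=t$ and $F(t)=t^2$, with $\gamma=(N-1)/2$. The Onsager cost corresponds to $F(t)=1-\sqrt{1-t^2}$, whose Taylor coefficients are nonnegative, with $\gamma=N-1$.

Two particles $(x,s),(x',s')\in\mathbb R^d\times\mathbb S$ have energy
$$U(x-x')+J(x-x')D(s,s').$$
Here $U$ and $J$ are even, measurable and compactly supported. The function $J$ is bounded and nonnegative, and $J(x)\ge J_0>0$ for $|x|\le R$. We set $r=R/(2\sqrt{d+3})$.

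Gibbs measures at inverse temperature $\beta$ and activity $\zeta$ are defined as usual. Given the particles outside a bounded region, those inside form a Poisson process of intensity $\zeta\,dx\,ds$ reweighted by $e^{-\beta H}$, where $H$ is the energy of the pairs with at least one particle inside.

**Definition 1.** Let $s_*$ be the orientation of a uniformly chosen particle of $[0,r)^d$, with $s_*=0$ if there is none. A Gibbs measure is *$\varepsilon$-ordered along $\mathbf e$* if it is invariant under translations and under the orthogonal maps of $\mathbb S$ fixing $\mathbf e$, and
$$\mathbb E\big[(s_*\cdot\mathbf e)^2\big]\ge1-\varepsilon .$$
When $F(t)=t$ we also require $\mathbb E[s_*\cdot\mathbf e]\ge1/2$.

For an $O(N)$-invariant measure the first expectation is at most $1/N$. Our main result concerns the purely repulsive gas, which is the analogue of the continuum Potts model with continuous spins.

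**Theorem 1.** *Let $U=0$, $\beta>0$ and $\varepsilon\in(0,1/8]$. There is $\zeta_0$ such that for all $\zeta\ge\zeta_0$ and all $\mathbf e\in\mathbb S$ there is a Gibbs measure that is $\varepsilon$-ordered along $\mathbf e$.*

Different axes give different measures. At small activity the Gibbs measure is unique by the usual expansion [21], so there is a phase transition. The second result concerns molecules with a hard core.

**Theorem 2.** *Suppose that $U=+\infty$ on $\{|x|<R_0\}$, that $U$ is bounded elsewhere, and that $0<2R_0<r$. Let $\varepsilon\in(0,1/8]$. There are $\beta_0,\mu_0$ such that for all $\beta\ge\beta_0$, $\zeta\ge e^{\beta\mu_0}$ and $\mathbf e\in\mathbb S$ there is a Gibbs measure that is $\varepsilon$-ordered along $\mathbf e$.*

Two questions are left open. Our energy does not couple the orientations to the direction of $x-x'$, so hard rods are not covered. We also do not rule out positional order in the extremal components of these measures.

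## 2 Two preliminary results on graphs

Let $X$ be a finite multigraph, possibly with self-loops, with a distinguished vertex $\partial$ and even degrees. A *pairing* is a perfect matching of the half-edges at each vertex other than $\partial$. It splits the edges into *trails*, which go from $\partial$ to $\partial$, and *cycles*, which avoid $\partial$. We write $\mathcal E_X(g)=\sum_{xy\in X}(g(x)-g(y))^2$.

The first lemma is an analogue of the sparsity of small sets. It says that trails seldom return to a set of edges that is well connected to $\partial$.

**Lemma 2.1.** *Suppose that $X$ has a pairing without cycles, and choose one uniformly. Let $W$ be a set of edges such that*
$$\Big(\sum_{xy\in W}\max(g(x),g(y))\Big)^2\le\rho\,\mathcal E_X(g)\quad\text{for all }g\ge0\text{ with }g(\partial)=0.\tag{2}$$
*Then $\mathbb E\sum_\tau|\tau\cap W|^2\le|W|+4\rho$, where the sum is over the trails.*

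*Proof.* Orient each trail by a fair coin. There are always $\deg(\partial)/2$ trails, so all outcomes are equally likely. Condition on the orientation of the edges, and write $a^-,a^+$ for the tail and head of an edge $a$. The pairing is now a family of independent uniform bijections from incoming to outgoing edges, one at each $x\ne\partial$, conditioned to have no cycle.

Let $\mathbb E_0$ refer to the unconditioned bijections. Set $\sigma(a,a')=1$ if $a^+\ne\partial$ and $a$ is mapped to $a'$, and $\sigma(a,a')=0$ otherwise. Then $P=\mathbb E_0\sigma$ describes the walk that takes uniform outgoing edges and is killed at $\partial$. Every edge leads to $\partial$, so $I-P$ is invertible.

For every matrix $A$,
$$\mathbb E_0\det(A-\sigma)=\det(A-P).$$
To see this, average over one vertex at a time and expand multilinearly in the rows of its incoming edges. A term with two rows from $\sigma$ has mean zero, since exchanging two values of the bijection changes its sign. The corresponding term for $P$ has two equal rows. The other terms are affine in the rows being averaged. Differentiating the identity in $A$ gives $\mathbb E_0\operatorname{adj}(I-\sigma)=\operatorname{adj}(I-P)$.

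The matrix $I-\sigma$ has one block for each trail and each cycle. A trail block has determinant $1$, and its inverse records whether $a'$ equals or comes after $a$. A cycle block has determinant $0$, and all entries of its adjugate equal $1$. So $\det(I-\sigma)$ is the indicator that there is no cycle, and $\operatorname{adj}(I-\sigma)$ is always nonnegative. Hence, for $a\ne a'$,
$$\mathbb P(a'\text{ comes after }a\text{ on a trail})\le(I-P)^{-1}(a,a').$$
Let $g(x)$ be the expected number of steps in $W$ made by the walk from $x$, with $g=0$ at $\partial$ and at isolated vertices. We get
$$\mathbb E\sum_\tau|\tau\cap W|^2\le|W|+2\sum_{a\in W}g(a^+).$$

For $x\ne\partial$ we have $\sum_{a^-=x}(g(a^-)-g(a^+))=|\{a\in W:a^-=x\}|$. Multiply by $g(x)$ and sum over $x$. Since in-degrees equal out-degrees, this gives
$$\tfrac12\mathcal E_X(g)=\sum_{a\in W}g(a^-)\le\sqrt{\rho\,\mathcal E_X(g)}.$$
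So $\mathcal E_X(g)\le4\rho$, and (2) gives $\sum_{a\in W}g(a^+)\le2\rho$. ∎

The second lemma is the only place where $d\ge3$ is used. On the boundary of an arbitrary finite set, it finds points that are cheap to describe and well connected to infinity from outside. Counting by binary trees is borrowed from the study of random interlacements ([22], [19]).

An *arrow* is an ordered pair $(z,z')$ of neighbours in $\mathbb Z^d$. A set of arrows is *separated* if their first points are at mutual distance at least $4$. Distances in $\mathbb Z^d$ are taken in the sup norm. For $B\subset\mathbb Z^d$, let $\mathcal D_B(v)$ be the sum of $(v(y)-v(y'))^2$ over the nearest-neighbour bonds with both ends outside $B$.

**Lemma 2.2.** *There are $K=K(d)\ge1$ and, for each $n\ge0$, a family $\mathcal T_n$ of at most $K^{2^n}$ separated sets of $2^n$ arrows, with the following property. For every finite $B\ni0$ there are $n$ and $T\in\mathcal T_n$ such that $z\notin B$ and $z'\in B$ for all $(z,z')\in T$, and*
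$$\Big(\sum_{(z,z')\in T}v(z)\Big)^2\le K2^n\,\mathcal D_B(v)\quad\text{for all finitely supported }v.$$

*Proof.* Let $M$ be a large odd integer, and let $\square_z$ be the cube of $M^d$ sites centred at $Mz$. Set $B_0=B$ and
$$B_{j+1}=\{z:\operatorname{diam}(B_j\cap\square_z)\ge6\}.$$
A box with sides at least $M$ stays connected when a cube of $6^d$ sites is removed. So for $z\notin B_{j+1}$, the set $\square_z\setminus B_j$ has a component $O_j(z)$ with at least $M^d-6^d$ sites. Set $v_0=v$, let $v_{j+1}(z)$ be a median value taken by $v_j$ on $O_j(z)$, and write $\mathcal D_j=\mathcal D_{B_j}(v_j)$. For large $j$, the set $B_j$ is empty and $v_j=0$.

We first compare the energies. Let $z,z'\notin B_{j+1}$ be neighbours and $\Pi=\square_z\cup\square_{z'}$. For $t$ strictly between $v_{j+1}(z)$ and $v_{j+1}(z')$, the set $\{y\in\Pi\setminus B_j:v_j(y)>t\}$ and its complement in $\Pi$ both have at least $M^d/4$ sites. By the isoperimetric inequality in a box, they are joined by at least $c_dM^{d-1}$ bonds. At most $4d\,6^d$ of these bonds touch $B_j$. Integrating over $t$ and using Cauchy–Schwarz,
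$$(v_{j+1}(z)-v_{j+1}(z'))^2\le C_dM^{2-d}\,\mathcal D_j(\Pi),$$
where $\mathcal D_j(\Pi)$ is the contribution to $\mathcal D_j$ of the bonds in $\Pi$. A bond lies in at most $2d$ such boxes. As $d\ge3$, we can fix $M$ so that $\mathcal D_{j+1}\le\mathcal D_j/8$.

Say that an arrow $(z,z')$ has *level $j$* if $z\notin B_j$ and $z'\in B_j$. We give two children to each arrow $(z,z')$ of level $j+1$. Define $\Pi$ as before, let $O$ be the component of $\Pi\setminus B_j$ containing $O_j(z)$, and let $Z$ be the set of sites of $O$ with a neighbour in $\Pi\cap B_j$.

Suppose that $\operatorname{diam}Z\le3$. Then $Z$ and its neighbours lie in a cube of $6^d$ sites. The rest of $\Pi$ is connected and meets $O$, and no path in it can leave $O$. So that cube contains $\Pi\cap B_j$, which contradicts $z'\in B_{j+1}$. Thus $\Pi$ contains two separated arrows $(y,y')$ of level $j$ with $y\in O$. These are the children. Summing along a path in $O$ shows that they satisfy
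$$(v_j(y)-v_{j+1}(z))^2\le2M^d\,\mathcal D_j(\Pi).\tag{3}$$

Let $n$ be the largest $j$ such that $B_j$ meets $\square_0$. Then $0\notin B_{n+1}$, so $\square_0$ contains an arrow $(y_*,y_*')$ of level $n$ with $y_*\in O_n(0)$. Comparing $v_n(y_*)$ successively with $v_{n+1}(0),v_{n+2}(0),\dots$ gives
$$|v_n(y_*)|\le M^{d/2}\sum_{j\ge n}\sqrt{\mathcal D_j}\le C8^{-n/2}\sqrt{\mathcal D_0}.$$

Let $T$ be the set of level $0$ descendants of this arrow. The boxes $\Pi$ of separated arrows are at distance more than $M$, so by induction each generation is separated. By (3) and Cauchy–Schwarz,
$$\Big|\sum_{T}v(z)\Big|\le2^n|v_n(y_*)|+C\sum_{j<n}2^j\sqrt{2^{n-j}\mathcal D_j}\le C'2^{n/2}\sqrt{\mathcal D_0}.$$
The tree has fewer than $2^{n+1}$ arrows. There are at most $4dM^d$ choices for the root, and for each other arrow given its parent. This bounds the number of possible sets $T$. ∎

## 3 Spins at fixed positions

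In this section $V$ is a finite set, $s_\partial=\mathbf e$, and the spins $(s_x)_{x\in V}$ have density proportional to $\exp(-\sum J_{xy}D(s_x,s_y))$. The sum is over the pairs of $V\cup\{\partial\}$, and the couplings $J_{xy}\ge0$ are arbitrary.

We use the random wire representation ([4], [14]). It rests on Wick's formula for the sphere:
$$\int\prod_{i=1}^{k}(s\cdot u_i)\,ds=c_k\sum_{\text{matchings}}\ \prod_{\{i,i'\}}u_i\cdot u_{i'},\qquad c_k=\frac1{N(N+2)\cdots(N+k-2)}.\tag{4}$$
The integral vanishes for odd $k$.

For each pair $xy$ and each $j$, take an independent Poisson number of *bundles*, with mean $J_{xy}f_j$, each made of $j$ parallel edges. Call the resulting multigraph $G$. Expanding the exponential shows that the partition function is the expectation of
$$\omega(G)=\int\prod_{xy\in G}s_x\cdot s_y\ \prod_{x\in V}ds_x=\prod_{x\in V}c_{\deg x}\sum_{\text{pairings}}N^{\#\text{cycles}}.$$
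From now on $G$ has the Poisson law reweighted by $\omega$. Given $G$, the pairing has law proportional to $N^{\#\text{cycles}}$.

**Lemma 3.1.** *(a) If some spins are held fixed, the partition function is largest when they all equal $\mathbf e$.*

*(b) Fix $j$ with $f_j>0$, let $n$ be the number of bundles of size $j$ between $x$ and $y$, and set $\theta=(J_{xy}f_j)^2N^{-j}$. Given all other bundles, $\mathbb P(n=0)\le2/(2+\theta)$, and $\mathbb P(n<l)\le l(l+1)/\theta$ for $l\ge1$.*

*Proof.* By (4), integrating some of the spins in $\prod_{xy\in G}s_x\cdot s_y$ leaves a polynomial with nonnegative coefficients in the scalar products of the others. This proves (a).

For (b), rotation invariance allows us to integrate $s_\partial$ as well. Integrating all spins except $s_x,s_y$ leaves a polynomial with nonnegative coefficients in $t=s_x\cdot s_y$. Since $\int t^{k+2}=\frac{k+1}{k+N}\int t^k$, adding two edges $xy$ multiplies $\omega$ by at least $1/N$. So
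$$\theta\,\mathbb P(n=i)\le(i+1)(i+2)\,\mathbb P(n=i+2),$$
and both bounds follow. ∎

We now count cycles by adding links one at a time, as in [18]. Here the count shows that few cycles pass through a large set of edges at one vertex.

**Lemma 3.2.** *Fix $G$ and $k$ vertices of $V$. Let $W$ be a set of edges, each with exactly one end among these vertices, and $m$ at each of them. The number $L$ of cycles meeting $W$ satisfies $\mathbb E\,e^L\le(em)^{eNk}$.*

*Proof.* At each of the $k$ vertices, unplug the $m$ half-edges of $W$ from their places in the matching, and plug them back according to a permutation. This does not affect the cycles avoiding $W$. Given the orbit of the pairing under these operations, the permutations may therefore be taken uniform and reweighted by $N^L\ge1$. It suffices to bound the mean of $(eN)^L$ for uniform permutations.

Plug the half-edges in one at a time. A cycle is created only if the chosen place is the other end of the path that ends with the current half-edge. When $i$ places are free at this vertex, that has probability at most $1/i$. The mean is thus at most $\prod_{i\le m}(1+eN/i)^k\le(em)^{eNk}$. ∎

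We will need information on only a small part of $G$.

**Definition 2.** Let $\Lambda\subset\mathbb Z^d$ be finite. A *$b$-backbone* of $G$ consists of:

- distinct vertices $h_z\in V$, called *hubs*, for some of the sites $z\in\Lambda$, together with $h_z=\partial$ for $z\notin\Lambda$;
- for some of the bonds $zz'$ meeting $\Lambda$, a choice of $b$ paths from $h_z$ to $h_{z'}$, each with one or two edges.

All these paths are edge-disjoint, and their middle vertices are neither hubs nor $\partial$.

A site of $\Lambda$ is *defective* if one of its $2d$ bonds has no paths. Fix $\delta\in(0,1/4]$. A site $z\in\Lambda$ is *spoiled* if it is not defective and at least $\delta b$ of the $2db$ backbone edges at $h_z$ lie on cycles. We write $B$ for the set of defective or spoiled sites.

By Lemma 3.2, a few cycles must carry many edges at the spoiled hubs. By Lemma 2.1, this is unlikely if those hubs are well connected to $\partial$. The next lemma makes the conflict quantitative.

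**Lemma 3.3.** *There are $c,b_0>0$, depending only on $d,N,\delta$, such that the following holds. Fix $G$, a $b$-backbone with $b\ge b_0$, and a separated set $T$ of $k\ge1$ arrows. Let $A_T$ be the event that $z\notin B$ and $z'$ is spoiled for all $(z,z')\in T$, and that*
$$\Big(\sum_Tv(z)\Big)^2\le2Kk\,\mathcal D_B(v)\quad\text{for all finitely supported }v\ge0.\tag{5}$$
*Then $\mathbb P(A_T)\le e^{-cbk}$.*

*Proof.* We may assume that every $z'$ lies in $\Lambda$ and is not defective. Let $W$ be the set of the $w=2dbk$ backbone edges at the hubs $h_{z'}$. Set $K'=81dK$. Choose an integer $\ell$, then $\alpha>0$, then $\alpha'\in(0,\alpha]$, so that
$$\frac{1+4K'}{\ell}\le\frac{\delta}{4de},\qquad \big(4d(\ell+2)+\ell\big)\alpha\le\frac\delta{4d},\qquad \alpha'\log\frac{eN}{\alpha'}\le\frac\alpha2 .$$

*Cutting the cycles.* Fix $S\subset W$ with $|S|\le\alpha'w$. Let $A_{T,S}$ be the event that $A_T$ holds and $S$ consists of exactly one edge from each cycle meeting $W$.

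Cut each edge of $S$ in the middle and attach both halves to $\partial$. Let $\mathbb P'$ be the law on pairings with weight $N^{\#\text{cycles}}$ in the cut graph. Cutting removes between $0$ and $|S|$ cycles, so $\mathbb P\le N^{|S|}\mathbb P'$.

Let $X_0$ be the graph on $V\cup\{\partial\}$ formed by the trails of the cut graph. Under $\mathbb P'$ and given $X_0$, its pairing is uniform among those without cycles, because the weight depends only on the pairing of the other edges.

*An exploration.* We reveal the pairing of $X_0$ in rounds $i=0,1,\dots$, and stop at the first failure. At the start of round $i$, let $X_i$ be obtained from $X_0$ by replacing each revealed piece of trail by a single edge. Given the past, the pairing of $X_i$ is still uniform among those without cycles.

An edge of $W$ is *fresh* if it is not in $S$, belongs to $X_0$, and is involved in no revealed pair. An arrow is *active* if fewer than $b/2$ of the edges of $W$ at $h_{z'}$ fail to be fresh. Let $W_i$ be the set of fresh edges at the hubs $h_{z'}$ of active arrows.

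In round $i$ we pick a uniform edge $a\in W$ and a uniform direction, independently of everything else. The round fails if $a\notin W_i$, or if $(X_i,W_i)$ does not satisfy (2) with $\rho=K'w$. Otherwise we follow the trail from $a$, revealing its pairs. The round succeeds as soon as we have crossed $\ell$ more edges of $W_i$, and it fails if we reach $\partial$ first.

Success requires $a$ to lie on a trail with more than $\ell$ edges of $W_i$. By Lemma 2.1, its probability given the past is at most
$$\frac{|W_i|+4K'w}{\ell w}\le\frac{\delta}{4de}.\tag{6}$$

*The exploration on $A_{T,S}$.* Fix a pairing in $A_{T,S}$. Then $X_0$ contains $W\setminus S$. Call a choice *right* if $a\in W_i$ lies on a cut cycle and is followed on its trail by at least $\ell$ edges of $W_i$. Suppose that $i\le\alpha w$ and that all earlier rounds succeeded with right choices. Only cut cycles have been explored, so $X_i$ still contains every edge of the trails of $G$.

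We check (2). Let $g\ge0$ vanish at $\partial$, and write $\mathcal E=\mathcal E_{X_i}(g)$ and $v(z)=g(h_z)$. Every edge of a backbone path touches one of its two ends, and edges at $\partial$ are never on cycles. So a bond that meets $\Lambda$ and has both ends outside $B$ keeps at least $b/2$ paths in $X_i$. This gives $\mathcal D_B(v)\le4\mathcal E/b$.

Likewise, the bond of an active arrow keeps at least $b/2-\delta b\ge b/4$ paths. So the sum of $(v(z')-v(z))^2$ over the active arrows is at most $8\mathcal E/b$. By (5) and Cauchy–Schwarz,
$$\begin{aligned}
\sum_{xy\in W_i}\max(g(x),g(y))&\le2db\sum_{\text{active}}v(z')+\sqrt{w\mathcal E}\\
&\le2db\,(\sqrt K+1)\sqrt{8k\mathcal E/b}+\sqrt{w\mathcal E}\ \le\ \sqrt{K'w\,\mathcal E}.
\end{aligned}$$
Thus (2) holds, and a right choice makes round $i$ succeed.

We next count the right choices. At most $|S|+i(\ell+1)$ edges are in $S$ or lost their freshness in a round in which their arrow was active. Each inactive arrow accounts for at least $b/2$ of them. Hence
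$$|W\setminus W_i|\le4d\big(|S|+i(\ell+1)\big).$$
The cut cycles form $|S|$ trails, and before cutting they contained at least $\delta bk=\delta w/(2d)$ edges of $W$. On each of these trails and in each direction, at most $\ell$ edges of $W_i$ are too close to the end. So the choice is right with probability at least
$$\frac\delta{2d}-4d(\ell+2)\alpha-\ell\alpha\ge\frac\delta{4d}.$$

*Conclusion.* Let $m=\lfloor\alpha w\rfloor$. The probability that $m$ rounds succeed is at least $\mathbb P'(A_{T,S})(\delta/(4d))^m$, and by (6) it is at most $(\delta/(4de))^m$. So $\mathbb P'(A_{T,S})\le e^{-m}$.

There are at most $(e/\alpha')^{\alpha'w}$ sets $S$. Lemma 3.2, which applies because $T$ is separated, bounds the probability that more than $\alpha'w$ cycles meet $W$. Therefore
$$\mathbb P(A_T)\le e^{-\alpha'w}(2edb)^{eNk}+e^{1-\alpha w/2}.$$
This is at most $e^{-cbk}$ when $b$ is large. ∎

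We can now give a criterion for order. It puts no upper bound on the couplings and no condition on the edges outside the backbone. This is what lets it take the place of a correlation inequality.

**Proposition 3.4.** *For every $\varepsilon>0$ there are $b$ and $\eta>0$, depending only on $d,N,\varepsilon$, with the following property. Let $\Lambda\ni0$ be finite. Let $V$, the couplings and the hubs be random, and given these, let $G$ and its pairing have the laws above. Suppose that the paths of a $b$-backbone are chosen without looking at the pairing, and that*
$$\mathbb P(\text{all sites of }A\text{ are defective})\le\eta^{|A|}\quad\text{for all }A\subset\Lambda.\tag{7}$$
*Then $\mathbb E[(s_{h_0}\cdot\mathbf e)^2]\ge1-\varepsilon$, where $s_{h_0}=0$ if there is no hub at $0$.*

*Proof.* If $0\in B$, Lemma 2.2 gives a set $T\in\mathcal T_n$. Either at least half of its sites $z'$ are defective, or $A_{T'}$ holds for a subset $T'\subset T$ with $|T'|\ge|T|/2$. By (7) and Lemma 3.3,
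$$\mathbb P(0\in B)\le\sum_{n\ge0}(2K)^{2^n}\big(\eta^{2^{n-1}}+e^{-cb2^{n-1}}\big).\tag{8}$$

It remains to relate cycles to spins. Condition on $G$, on the backbone and on the matchings at all vertices other than $h_0$. Some even number $k$ of the half-edges at $h_0$ lead to $\partial$ before returning to $h_0$. The others are joined in pairs by *arcs*. Integrating the other spins by (4) leaves the weight $(s\cdot\mathbf e)^k$ for the spin $s$ at $h_0$, times a factor $s\cdot s=1$ for each arc. Therefore
$$\mathbb E[(s_{h_0}\cdot\mathbf e)^2]=\mathbb E\Big[\frac{k+1}{k+N};\ h_0\text{ exists}\Big].$$

Now replace the factor $s\cdot s$ of one arc by $(s\cdot\mathbf e')^2$, where $\mathbf e'$ is a unit vector orthogonal to $\mathbf e$. This multiplies the integral over $s$ by $1/(k+N)$. In the expansion (4), it removes the matchings that put this arc on a trail and divides the other terms by $N$. So each arc lies on a cycle with conditional probability $N/(k+N)$.

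Suppose that $0$ is not defective, and let $\phi$ be the fraction of backbone edges at $h_0$ that lie on cycles. Its conditional mean is at least
$$\Big(1-\frac k{2db}\Big)\frac N{k+N}\ge\frac N{k+N}-\frac Nb .$$
Hence
$$\mathbb E[(s_{h_0}\cdot\mathbf e)^2]\ge\mathbb E[1-\phi;\ 0\text{ not defective}]-\frac Nb\ge(1-\delta)\,\mathbb P(0\notin B)-\frac Nb .$$
We choose $\delta$ small, and then $b$ large and $\eta$ small in (8). ∎

## 4 The fluids

Consider the fluid in $[-L,L]^d$, with frozen particles of orientation $\mathbf e$ at the points of $r\mathbb Z^d$ outside this box. Fix any half-open cube $Q_0$ of side $r$ in the box. Its translates $Q_z=Q_0+rz$ are called *cells*, and $\Lambda$ is the set of $z$ for which $Q_z$ lies in the box.

Given the positions, the orientations form a system as in Section 3, with the frozen particles merged into $\partial$. By the choice of $r$, two particles in the same cell or in neighbouring cells have coupling at least $\beta J_0$. The same holds for $\partial$ and a particle of $Q_z$ when $z\in\Lambda$ has a neighbour outside $\Lambda$.

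In each nonempty cell of $\Lambda$ we choose the hub uniformly. We take $b$ and $\eta$ from Proposition 3.4. Given an integer $n$, a site of $\Lambda$ is *poor* if its cell contains fewer than $n$ particles. Both theorems reduce to the following statement.

**Lemma 4.1.** *For each integer $\Delta\ge1$ there is $\eta_1>0$, depending only on $d,N,\varepsilon,\Delta$, such that an $\varepsilon$-ordered Gibbs measure exists whenever, for some $n$ and all $L,Q_0$, the paths can be chosen so that:*

1. *any $j$ sites at mutual distance at least $\Delta$ are all poor with probability at most $\eta_1^j$;*
2. *given the positions and hubs, any $j$ disjoint bonds that meet $\Lambda$ and have no poor end are all without paths with probability at most $\eta_1^j$.*

*Proof.* A set $A\subset\Lambda$ has a subset $A'$ of size at least $|A|(\Delta+2)^{-d}$ whose sites are at mutual distance at least $\Delta+2$. A site can be defective for $4d+1$ reasons: it or a neighbour is poor, or one of its bonds has neither a poor end nor paths. So all sites of $A'$ are defective with probability at most $((4d+1)\eta_1)^{|A'|}$. This gives (7) for small $\eta_1$, and hence $\mathbb E[(s_{h_0}\cdot\mathbf e)^2]\ge1-\varepsilon$.

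If $F(t)=t$, set $s^\pm=s\cdot(\mathbf e\pm\mathbf e')/\sqrt2$. Given everything else, the signs of the $s_x^-$ form a ferromagnetic Ising model in a nonnegative field. So the conditional mean of $s_{h_0}^-$ is nonnegative. Since $s^+\le1$, and $\mathbb E[s_{h_0}\cdot\mathbf e']=0$ by symmetry,
$$1-2\varepsilon\le\mathbb E\big[(s_{h_0}\cdot\mathbf e)^2-(s_{h_0}\cdot\mathbf e')^2\big]=2\,\mathbb E[s_{h_0}^+s_{h_0}^-]\le\sqrt2\,\mathbb E[s_{h_0}\cdot\mathbf e].$$
For $\varepsilon\le1/8$ this gives $\mathbb E[s_{h_0}\cdot\mathbf e]\ge1/2$.

Finally, translate the configuration by a uniform point of the box and let $L\to\infty$. In both theorems, the law in a fixed bounded region inside the box has a uniformly bounded density with respect to the Poisson process. So a subsequence converges on all bounded measurable local functions. The limit has the required symmetries, and it is a Gibbs measure because the range is finite. The bounds above hold for every $Q_0$ in the box, so they pass to the limit. ∎

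For hard spheres, one particle per cell is enough.

*Proof of Theorem 2.* Take $n=\Delta=1$. If a cell is empty, a particle can be inserted anywhere in its central cube of side $r-2R_0$. The hard core bounds the number of particles in range, so the insertion costs energy at most a constant $C$. Given the outside, the cell is therefore empty with probability at most $e^{C\beta}\zeta^{-1}(r-2R_0)^{-d}$. This gives condition 1 for $\mu_0=C+1$ and large $\beta$.

We give a bond $b$ paths of length one whenever its hubs are joined by at least $2db$ edges. The paths can be taken disjoint, since at most $2d$ bonds share the same pair of hubs. Condition 2 holds for large $\beta$ by Lemma 3.1(b). ∎

For the repulsive gas, the insertion of particles is more delicate. An empty cell could be surrounded by dense cells with conflicting orientations, and then no orientation would be cheap. Lemma 3.1(a) allows us to align these cells first.

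**Lemma 4.2.** *Let $U=0$ and fix $\beta$ and $n$. For $z\in\Lambda$, let the block of $z$ be the union of the cells within interaction range of $Q_z$. Given the positions outside this block, the probability that $z$ is poor tends to $0$ as $\zeta\to\infty$, uniformly in these positions and in $L,Q_0,z$.*

*Proof.* All probabilities are conditional on the positions outside the block. Constants may depend on $d,N,F,J,\beta$. Let $\nu$ be the number of cells in the block, and set $m=\zeta^{1/(1+\gamma)}$. Frozen particles are not counted as particles of a cell.

The quantity $2D(s,s')$ is the squared distance between the images of $s$ and $s'$ under $s\mapsto\bigoplus_j\sqrt{f_j}\,s^{\otimes j}$. So
$$D(s,s'')\le2D(s,s')+2D(s',s'').\tag{9}$$

*Dense cells are internally aligned.* For a cell $Q$ of the block with $n_Q\ge1$ particles, let $E_Q=\min_{x\in Q}\sum_{y\in Q}D(s_x,s_y)$. Its internal energy is at least $J_0n_QE_Q/2$. All interactions are nonnegative, and the partition function of $Q$ given the outside is at least $1$. So the probability of an event in $Q$ is at most its weight computed with this lower bound on the energy.

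Put $c_0=\beta J_0/4$. Summing over the minimizing particle and using (1),
$$\mathbb P(n_Q=l,\ E_Q\ge t)\le\frac{(\zeta r^d)^l}{l!}\,l\,e^{-c_0lt}\Big(\int e^{-c_0lD(s,\mathbf e)}ds\Big)^{l-1}\le\Big(C\Big(\frac ml\Big)^{1+\gamma}e^{-c_0t}\Big)^l .$$
Call the configuration *tame* if every cell of the block has $n_Q\le C_1m$, and has $E_Q\le C_1(1+\log_+(m/n_Q))$ whenever $n_Q\ge\sqrt m$. If $C_1$ is large enough, tameness fails with probability at most $Ce^{-\sqrt m}$.

*A gap in the densities.* Let $A>1$ be a constant to be chosen. By the pigeonhole principle, there is $\lambda\in\{A^i\log\log m:0\le i\le\nu\}$ such that no $n_Q$ lies in $[me^{-A\lambda},me^{-\lambda})$. For large $m$ we have $me^{-A\lambda}\ge\sqrt m>n$.

Fix such a value $\lambda$ and a division of the block into *dense* and *sparse* cells, with $Q_z$ sparse. Let $\mathcal P$ be the event that the dense cells have $me^{-\lambda}\le n_Q\le C_1m$ and the sparse cells have $n_Q<me^{-A\lambda}$. This event depends only on the positions. There are boundedly many choices, so it suffices to prove that $\mathbb P(\mathcal P,\text{tame})\to0$.

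*Filling the cell.* Let $Y$ be the sum of $D(\mathbf e,s_x)$ over the particles of the dense cells, and set $C_2=6\nu C_1+1$. We claim that for large $m$,
$$\mathbb P(\mathcal P,\ Y\le C_2\lambda)\le e^{-\sqrt m}.\tag{10}$$
Condition on everything outside the sparse cells, in a way compatible with this event. The configurations of the sparse cells allowed by $\mathcal P$ have total weight at most $\exp(Cme^{-A\lambda}\log m)$.

Consider instead $l\le m$ particles in $Q_z$, all with $D(\mathbf e,s)\le1/m$, and leave the other sparse cells empty. By (9) their Boltzmann factor is at least $e^{-C_3\lambda l}$, where $C_3$ does not depend on $A$. By (1) their total weight is at least $(cme^{-C_3\lambda})^l/l!$. This is at least $e^l$ for $l=\lfloor cme^{-C_3\lambda-1}\rfloor$.

Take $A=C_3+2$. Since $e^\lambda\ge\log m$, the ratio of the first weight to the second is at most $e^{-l/2}\le e^{-\sqrt m}$ for large $m$. This proves (10).

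*Aligning the dense cells.* Set $\kappa=(\log m)^2$. Introduce a spin $u_Q\in\mathbb S$ for each dense cell, and define
$$\Phi(u)=\mathbb E\Big[1_{\mathcal P}\exp\Big(-\kappa\sum_{Q\text{ dense}}\ \sum_{x\in Q}D(u_Q,s_x)\Big)\Big].$$
Given the positions, the expectation is proportional to a partition function with the additional fixed spins $u_Q$. By Lemma 3.1(a) and (10),
$$\Phi(u)\le\mathbb E[1_{\mathcal P}e^{-\kappa Y}]\le e^{-\sqrt m}+e^{-C_2\kappa\lambda}.$$

In a tame configuration in $\mathcal P$, suppose that $D(u_Q,s_x)\le1/m$ for the particle $x$ attaining $E_Q$. Then (9) gives $\sum_{y\in Q}D(u_Q,s_y)\le2E_Q+2C_1\le6C_1\lambda$. By (1),
$$\int\Phi(u)\,du\ge\mathbb P(\mathcal P,\text{tame})\,(cm^{-\gamma})^\nu e^{-(C_2-1)\kappa\lambda}.$$
Comparing the two bounds,
$$\mathbb P(\mathcal P,\text{tame})\le Cm^{\gamma\nu}\big(e^{C_2\kappa\lambda-\sqrt m}+e^{-\kappa\lambda}\big),$$
which tends to $0$. ∎

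In Theorem 1 the individual couplings need not be large, so we join the hubs through their many common neighbours.

*Proof of Theorem 1.* Choose $\Delta$ so that cells at distance at least $\Delta$ lie outside each other's blocks, and take $\eta_1$ from Lemma 4.1. By Lemma 3.1(b), there is $q>0$ such that a pair with coupling at least $\beta J_0$ is joined by an edge with probability at least $q$, given the edges of all other pairs. Choose $n'$ with
$$\mathbb P\big(\mathrm{Bin}(n',q^2)<b\big)\le\eta_1,$$
and set $n=1+2dn'$.

In each cell of $\Lambda$ that is not poor, select $2d$ disjoint groups of $n'$ particles other than the hub. Consider the bonds that meet $\Lambda$ and have no poor end. Assign to each its own group, taken from one of its ends in $\Lambda$. If at least $b$ particles of the group are joined to both hubs, they provide $b$ paths of length two.

Different bonds use different pairs of vertices, and the indicators that these pairs are joined dominate independent Bernoulli variables of mean $q$. This gives condition 2 of Lemma 4.1. For large $\zeta$, condition 1 follows by applying Lemma 4.2 to one site after another. ∎
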